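\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\inj}{\operatorname{inj}}
\numberwithin{equation}{section}
\begin{document}
\title{Adams Inequality and the Compactness of Isospectral Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on any closed four-manifold the metrics with a given conformal class and a given Laplace spectrum form a compact set in the $C^\infty$ topology, modulo the M\"obius group in the case of the sphere. No curvature or smallness assumption is made. The proof combines a local inequality for spectral densities, based on the Adams inequality, with a covering argument. We also prove that the closed three-manifolds with a given spectrum form a compact set. In particular they have finitely many diffeomorphism types.
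\end{abstract}

\maketitle
\noindent MSC2020 Classification: \emph{58J53, 53C18, 46E35}\\
Keywords: \emph{Adams inequality, isospectral metrics, conformal geometry}

\section{Introduction}
This article deals with a problem through which the Adams inequality entered conformal geometry: that of controlling a metric by its spectrum in the critical dimension four. We solve it in every conformal class (Theorem \ref{four}). In dimension three we solve it with no restriction on the metrics (Theorem \ref{three}).

Recall that in dimension four $H^2$ just fails to embed in $L^\infty$. Adams \cite{A} proved the sharp substitute: for a bounded domain $\Omega\subset\R^4$,
\begin{equation}\label{adams}
\sup_{u\in C_c^\infty(\Omega),\ \int|\Delta u|^2\le1}\ \int_\Omega e^{32\pi^2u^2}\,dx\le C|\Omega|.
\end{equation}
Fontana \cite{F} extended this to closed manifolds. Karmakar and Sandeep \cite{KS}, motivated by the $Q$-curvature equation, obtained a version for the critical GJMS operator on hyperbolic space. In geometry such inequalities bound a conformal factor $e^{2u}$ in every $L^q$, $q<\infty$, in terms of a scale invariant energy. They do not prevent this energy from concentrating.

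Two closed Riemannian manifolds are \emph{isospectral} if their Laplace--Beltrami operators have the same eigenvalues, with multiplicity. Osgood, Phillips and Sarnak \cite{OPS} proved that isospectral sets of surfaces are compact in the $C^\infty$ topology. In dimension three, compactness within a conformal class is due to Brooks--Perry--Yang \cite{BPY} and Chang--Yang \cite{CY1}. For general three-manifolds it was proved by Anderson \cite{An} and Brooks--Perry--Petersen \cite{BPP} under additional hypotheses, such as a lower bound for the length of closed geodesics or a bound for the Sobolev constant. In dimension $N$, Gursky \cite{Gu} treated conformal metrics with curvature bounded in $L^p$, $p>N/2$, and Zhou \cite{Z} treated metrics with uniformly bounded curvature.

In dimension four the heat invariants bound the curvature in $L^2$, which is the scale invariant norm. Branson, Chang and Yang \cite{BCY,CY2} used \eqref{adams} and the determinants of conformally covariant operators to bound conformal factors in $H^2$. Their estimate requires a conformal invariant to lie below a threshold, a condition which can fail for hyperbolic manifolds. Smooth compactness is known under smallness assumptions on the curvature, see Chen--Xu \cite{CX} and Liu--Wang \cite{LW}. Our aim is to remove the additional hypotheses in dimensions four and three. To our knowledge both problems were open.

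\begin{thm}\label{four}
Let $(M,g_0)$ be a closed connected four-manifold and let $g_j=e^{2u_j}g_0$ be a sequence of isospectral metrics. Then there are conformal diffeomorphisms $\Phi_j$ of $(M,g_0)$ such that a subsequence of $\Phi_j^*g_j$ converges in $C^\infty$ to a Riemannian metric. Unless $(M,g_0)$ is conformal to the round sphere, one can take $\Phi_j=\mathrm{id}$.
\end{thm}

\begin{thm}\label{three}
Let $(M_j,g_j)$ be a sequence of isospectral closed connected manifolds of dimension $N\geq2$. If $N\ge4$, assume that $\int|\Rm_{g_j}|^p\,dv_{g_j}$ is bounded for some $p>N/2$. Then, along a subsequence, there are diffeomorphisms $\Phi_j:M\to M_j$ from a fixed manifold such that $\Phi_j^*g_j$ converges in $C^\infty$ to a Riemannian metric. In particular the spectrum of a closed three-manifold determines its diffeomorphism type up to finitely many possibilities.
\end{thm}

Eigenvalues depend continuously on the metric, so the limits have the same spectrum. We do not treat arbitrary metrics in dimension four, where orbifold singularities would have to be excluded.

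Both proofs use the fact that the spectrum fixes the \emph{remainder} in the asymptotic expansion of a trace, as well as the coefficients. We evaluate a trace near the smallest scale on which the metrics degenerate and show that the remainder is not small there. In dimension three a short closed geodesic makes the trace too large. In dimension four concentration of curvature makes it too small.

Several ideas come from earlier work. Closed geodesics were detected in the heat trace by Colin de Verdi\`ere \cite{CV}. The positivity of the second heat invariant was used in metric scattering by S\'a Barreto and Tang \cite{ST,T}. The analysis of conformal factors in Section 4.1 is close to \cite{LZ,CL}. Summing a quadratic local estimate over a covering by M\"obius charts is the scheme of \cite{AT,KS}.

Section 3 introduces the spectral density that we estimate. The theorems are proved in Sections 4 and 5. Section 5 depends only on Section 2.2.

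\section{Notations and Preliminaries}
\subsection{Notations}
We write $\Rm$, $\Ric$, $R$, $A$ for the Riemann, Ricci, scalar and Schouten curvatures, and $\Delta_g=\operatorname{div}\nabla$. The Euclidean metric is $\delta$, and $B_s=\{x\in\R^4:|x|<s\}$. Constants $C,c>0$ may depend on $g_0$ and on the common spectrum.

In dimension four let $g=e^{2\omega}h$ and $W=\Delta_h\omega+|d\omega|_h^2$. Then
\begin{gather}
e^{2\omega}R_g=R_h-6W,\qquad e^{2\omega}(-\Delta_g)e^{-2\omega}=e^{-\omega}(-\Delta_h+W)e^{-\omega},\label{conf}\\
A_g=A_h-\nabla_h^2\omega+d\omega\otimes d\omega-\tfrac12|d\omega|_h^2\,h.\label{sch}
\end{gather}
We use the Adams inequality through the following consequence. On a bounded smooth domain or a torus, for $a\in\R$ and $1\le q<\infty$, the map $\omega\mapsto e^{a\omega}$ is smooth from $H^2$ to $L^q$, and is bounded on bounded sets.

\begin{lem}\label{length}
Let $g=e^{2\omega}h$ be smooth on $\{a\le|x|\le b\}\subset\R^4$, where $0<a<b$, with $\|\omega\|_{H^2}+\|h-\delta\|_{C^0}\le\e$. Then a curve joining the two boundary spheres has $g$-length at least $b-a-C(a,b)\e$.
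\end{lem}
\begin{proof}
Send $s\in[a,b]$ to the first point of the curve with $|x|=s$, and let $\nu$ be the image of Lebesgue measure. The length is at least $(1-C\e)\int(1+\omega)\,d\nu$. A ball of radius $s$ has $\nu$-measure at most $2s$, and the kernel of $(1-\Delta)^{-2}$ has a logarithmic singularity. So $\nu$ is bounded in $H^{-2}(\R^4)$, and $|\int\omega\,d\nu|\le C\e$.
\end{proof}

\subsection{The heat invariants}
On a closed $N$-manifold,
\begin{equation}\label{heat}
\Tr e^{t\Delta_g}\sim(4\pi t)^{-N/2}\sum_{m\ge0}a_mt^m\quad(t\to0),\qquad a_m=\int\alpha_m\,dv_g,
\end{equation}
where the $\alpha_m$ are the local heat coefficients. We have $a_0=\Vol(g)$, $a_1=\frac16\int R\,dv_g$ and $a_2=16\pi^2\int U_g\,dv_g$, with
\[
U_g=\frac{5R^2-2|\Ric|^2+2|\Rm|^2}{360\cdot16\pi^2}.
\]
For $N=2,3,4$ the numerator equals $6R^2$, $\;3R^2+6|\Ric|^2$ and $2|\mathrm{Weyl}|^2+2|\Ric|^2+\frac{13}3R^2$ respectively. Hence
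\begin{equation}\label{pos}
U_g\ge c|\Rm|^2\qquad\text{if }N\le4.
\end{equation}
Gilkey \cite{Gi} (see also \cite{BPP}) proved that for $m\ge1$
\begin{equation}\label{gilkey}
(-1)^ma_{m+2}=\int\big(c_m|\nabla^mR|^2+d_m|\nabla^m\Ric|^2+P_m\big)dv_g,\qquad c_m,d_m>0.
\end{equation}
Here $P_m$ is a universal linear combination of contractions of $\nabla^{i_1}\Rm\otimes\dots\otimes\nabla^{i_q}\Rm$ with $q\ge3$ and $i_1+\dots+i_q=2(m+2-q)$.

\begin{lem}\label{deriv}
Consider isospectral closed $N$-manifolds with $\int|\Rm|^2dv\le C$. If $K\ge\max\{1,\sup|\Rm|\}$ and $0<r\le\min\{\inj,K^{-1/2}\}$, then
\[
\sup|\nabla^m\Rm|\le C_m\,r^{-N/2}K^{m/2}\qquad\text{for all }m\ge0.
\]
\end{lem}
\begin{proof}
Put $I_m=\int|\nabla^m\Rm|^2$. Hamilton's inequality \cite[\S12]{H1} states that
\[
\int|\nabla^i\Rm|^{2n/i}\le C(n,N)\sup|\Rm|^{2n/i-2}\,I_n,\qquad1\le i\le n.
\]
Take a term of $P_m$ and put $n=m+2-q$. After integrating by parts we may assume that every $i_l\le n$. By H\"older's inequality its integral is at most $CK^{q-2}I_n$ in absolute value. For $m\geq1$ the Bianchi identities give $I_m=\int(4|\nabla^m\Ric|^2-|\nabla^mR|^2)$ up to terms of the same type. So \eqref{gilkey} yields
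\[
I_m\le C_m+C_m\sum_{n<m}K^{m-n}I_n,
\]
and $I_m\le C_mK^m$ by induction. Balls of radius $r$ are uniformly bi-Lipschitz to Euclidean balls. The scalar Sobolev inequalities and Kato's inequality therefore give $\sup|S|\le Cr^{-N/2}\sum_{l\le N}r^l\|\nabla^lS\|_{L^2}$ for any tensor $S$. Take $S=\nabla^m\Rm$ and use $r^2K\le1$.
\end{proof}

\section{A local spectral density}
In this section and the next, $N=4$. Let $\mathcal A$ be the convex set of real functions $f$ on $[0,\infty)$ such that $f(0)=1$ and $\tau\mapsto f(\tau^2)$ has Fourier transform in $C_c^\infty(-1,1)$. If $f\in\mathcal A$ and $0<t\le1$, then $f_t=f(t\,\cdot)\in\mathcal A$. Write $If(\lambda)=\int_\lambda^\infty f$, and define $c_f=I^2f(0)/(16\pi^2)$ and
\[
F(\lambda)=\frac1{96\pi^2\lambda}\int_0^1\big[4I^2f(z)-4I^2f(0)+2(\lambda-z)If(z)\big]ds,\qquad z=s(1-s)\lambda.
\]
Then $F(0)=If(0)/(96\pi^2)$, and $F(\tau^2)$ is entire of exponential type at most $1$. Using $z$ as the variable of integration near $s=0,1$, we see that $F$ is a smooth function of $(1+\lambda)^{-1}\in[0,1]$ which vanishes at $\lambda=\infty$. By the Paley--Wiener theorem, the Fourier transform of $F(\tau^2)$ is continuous and supported in $[-1,1]$.

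\begin{defi}
For a smooth complete metric $g$, let $K_f$ be the restriction to the diagonal of the kernel of $f(-\Delta_g)$ with respect to $dv_g$. We set
\[
E_f(g)=K_f-c_f-F(-\Delta_g)R_g.
\]
\end{defi}

This is linear in $f$. By the finite propagation speed of $\cos(s\sqrt{-\Delta_g})$, its value at $x$ depends only on the metric in $B_g(x,1)$. We call this property \emph{locality}. On a closed manifold
\begin{equation}\label{int}
\int E_f(g)\,dv_g=\Tr f(-\Delta_g)-c_f\Vol(g)-F(0)\int R_g\,dv_g,
\end{equation}
which is a spectral invariant.

\begin{lem}\label{basic}
{\rm(i)} $E_f$ and its first variation vanish at the Euclidean metric.

{\rm(ii)} $E_{f_t}(g)=t^{-2}E_f(g/t)\to U_g$ locally uniformly as $t\to0$. For a smooth family of metrics the derivatives in the parameters also converge.
\end{lem}
\begin{proof}
(i) Clearly $K_f=c_f$ on $\R^4$. By locality the first variation at a point is a compactly supported distribution, so it suffices to test it on plane waves. It vanishes on Lie derivatives of $\delta$ by naturality, and on transverse trace-free waves by rotation invariance.

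It remains to consider the conformal variation $\omega=e^{i\xi\cdot x}$. Put $\lambda=|\xi|^2$. The variation of the operator in \eqref{conf} maps $e^{ip\cdot x}$ to $-(|p|^2+|p+\xi|^2+\lambda)e^{i(p+\xi)\cdot x}$. So the variation of $e^{4\omega}K_f$ is $e^{i\xi\cdot x}$ times
\begin{multline*}
-\int_0^1\!\!\int_{\R^4}f'\big((1-s)|p|^2+s|p+\xi|^2\big)\big(|p|^2+|p+\xi|^2+\lambda\big)\frac{dp\,ds}{(2\pi)^4}\\
=\frac1{16\pi^2}\int_0^1\big[4I^2f(z)+2(\lambda-z)If(z)\big]ds=4c_f+6\lambda F(\lambda),
\end{multline*}
where we replaced $p$ by $p-s\xi$. The variation of $R$ is $6\lambda e^{i\xi\cdot x}$, and (i) follows.

(ii) The identity follows by scaling. Hadamard's parametrix gives the standard expansion
\[
K_{f_t}=c_ft^{-2}+F(0)t^{-1}R+U_g+c'\Delta_gR+O(t).
\]
The last term in $E_{f_t}(g)$ is $t^{-1}F(-t\Delta_g)R=t^{-1}F(0)R-F'(0)\Delta_gR+O(t)$. Both expansions can be differentiated in parameters. So the limit is $U_g+c''\Delta_gR$, and $c''=0$ by (i).
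\end{proof}

Let $E_f^{(2)}(k)$ and $U^{(2)}(k)$ be the quadratic Taylor terms of $E_f(\delta+k)$ and $U_{\delta+k}$. By \eqref{pos}, $U^{(2)}(k)\ge0$ pointwise. Let $\T=\R^4/(20\mathbb Z)^4$. The Adams inequality allows us to expand $E_f$ without an $L^\infty$ bound on the conformal factor.

\begin{lem}\label{taylor}
Let $g=e^{2\omega}h$ be smooth on $\T$, with $\e=\|\omega\|_{H^2}+\|h-\delta\|_{C^2}$ small depending on $f$. Put $k=2\omega\delta+h-\delta$. Then
\begin{equation}\label{cubic}
\big\|(E_f(g)-U_g)\sqrt{\det g}-E_f^{(2)}(k)+U^{(2)}(k)\big\|_{L^1(\T)}\le C_f\e^3.
\end{equation}
Moreover, for all smooth symmetric tensors $k,k'$ the polarization satisfies
\begin{equation}\label{bil}
\|E_f^{(2)}(k,k')\|_{L^1(\T)}\le C_f\sum_{l=0}^2\|k\|_{C^l}\|k'\|_{C^{2-l}}.
\end{equation}
\end{lem}
\begin{proof}
Put $J=\sqrt{\det h}$. By \eqref{conf}, multiplication by $J^{1/2}e^{2\omega}$ conjugates $(1-\Delta_g)^{-1}$ to the self-adjoint operator
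\[
\mathcal R=J^{1/2}e^\omega\big(-\partial_iJh^{il}\partial_l+J(W+e^{2\omega})\big)^{-1}e^\omega J^{1/2}\quad\text{on }L^2(dx).
\]
By the Adams inequality, $W+e^{2\omega}\in L^2$ and $e^\omega\in L^6$ depend smoothly on $(\omega,h)\in H^2\times C^2$. Since $H^1\subset L^4$, the inverse in the middle is a smooth function of $(\omega,h)$ near $(0,\delta)$, with values in the operators $H^{-1}\to H^1$. Multiplication by $b\in L^6$, as a map $H^1\to L^2$, has norm at most $C\|b\|_{L^6}$ in the Schatten class $S_6$. This is the periodic Kato--Seiler--Simon inequality \cite[Ch.~4]{S}. So $\mathcal R$ is smooth with values in $S_3$.

The operators $f(-\Delta_g)$ and $F(-\Delta_g)$ are conjugate to $\mathcal R^3G_1(\mathcal R)$ and $G_2(\mathcal R)$ for some $G_i\in C_c^\infty(\R)$. By Fourier inversion and Duhamel's formula, $G_i(\mathcal R)$ is smooth in the operator norm. Taking the diagonal is a bounded map $S_1\to L^1$. Hence $K_f\sqrt{\det g}$ is smooth with values in $L^1$. The same holds for $\sqrt{\det g}$, for $U_g\sqrt{\det g}$, and for
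\[
\sqrt{\det g}\,F(-\Delta_g)R_g=J^{1/2}e^{2\omega}\,G_2(\mathcal R)\big[J^{1/2}(R_h-6W)\big].
\]
Taylor's formula and Lemma \ref{basic}(i) give \eqref{cubic}.

Now take $\omega=0$. The formula for $\mathcal R$ shows that $K_f\in L^1$ and the bounded operator $F(-\Delta_h)$ depend smoothly on $h\in C^0$. Derivatives of $k,k'$ therefore enter only through the first two variations of $R_h$. This gives \eqref{bil}.
\end{proof}

\begin{lem}\label{quad}
For every $\theta>0$ there is $f\in\mathcal A$ such that, for all smooth $k$ and all smooth $w\ge0$ on $\T$,
\[
\int_\T w\big(E_f^{(2)}(k)-U^{(2)}(k)\big)dx\le\theta\|w\|_{C^{10}}\|k\|_{H^2}^2.
\]
\end{lem}
\begin{proof}
Start with any $f\in\mathcal A$. By translation invariance,
\[
E_f^{(2)}(ae^{i\xi\cdot x},be^{i\eta\cdot x})=e^{i(\xi+\eta)\cdot x}\,m(\xi,\eta)[a,b]\qquad\text{on }\R^4.
\]
Let $m_0$ be the corresponding symbol of $U^{(2)}$, a homogeneous polynomial of degree four. Put $n=(1+|\xi|^2+|\eta|^2)^{1/2}$. Locality and \eqref{bil}, applied to cut off plane waves, show that $m$ is smooth and $|m|\le Cn^2$.

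The symbol for $f_t$ is $m_t=t^{-2}m(\sqrt t\xi,\sqrt t\eta)$. It tends to $m_0$ by Lemma \ref{basic}(ii), so the Taylor series of $m$ begins with $m_0$. With $s=\sqrt t\,n$ we get
\[
|m_t-m_0|\le Cn^4s\quad(s\le1),\qquad|m_t|\le Cn^4s^{-2}\quad(s\ge1).
\]
Replace $f$ by $L^{-1}\int_{e^{-L}}^1f_t\,dt/t\in\mathcal A$. The new symbol $\bar m$ satisfies
\[
\bar m-m_0=-\gamma(n)m_0+O(n^4/L),\qquad\gamma(n)=\min\{1,2L^{-1}\log n\}.
\]
Write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. Both $\gamma(\langle\xi\rangle)$ and $\gamma(\langle\eta\rangle)$ are within $CL^{-1}\langle\xi+\eta\rangle$ of $\gamma(n)$, and hence so is their geometric mean. Therefore
\[
\bar m-m_0=-\gamma(\langle\xi\rangle)^{1/2}\gamma(\langle\eta\rangle)^{1/2}m_0+O\big(L^{-1}\langle\xi+\eta\rangle^5\langle\xi\rangle^2\langle\eta\rangle^2\big).
\]
Let $\tilde k$ be the image of $k$ under the Fourier multiplier $\gamma(\langle\xi\rangle)^{1/2}$. Expanding in Fourier series and using Young's inequality, we find that the integral in the lemma equals
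\[
-\int_\T w\,U^{(2)}(\tilde k)\,dx+O\big(L^{-1}\|w\|_{C^{10}}\|k\|^2_{H^2}\big).
\]
The first term is nonpositive. Take $L$ large.
\end{proof}

\section{Proof of compactness in dimension four}
We rescale the metrics at their smallest scale and describe the limits. Then we estimate $E_f$ locally, and add the estimates by a covering argument.

\subsection{Basic lemmas}
\begin{lem}\label{reg}
There is $\e_0>0$ with the following property. If $g=e^{2\omega}h$ is smooth on $\overline{B_2}$ and $\e=\|R_g\|_{L^2(dv_g)}+\|h-\delta\|_{C^2}\le\e_0$, then $\omega=\psi+\vartheta$ with
\[
\|\psi\|_{H^2(B_1)}\le C\e,\qquad\|\partial\vartheta\|_{W^{1,3}(B_1)}\le C.
\]
\end{lem}
\begin{proof}
By \eqref{conf}, $\|W\|_{L^2}\le C\e$. Since $H^2\subset W^{1,4}$, the contraction principle gives a solution $\psi\in H^2\cap H^1_0(B_2)$ of $\Delta_h\psi+|d\psi|_h^2=W$ with norm at most $C\e$. It is smooth in $B_2$, because $\Delta_he^\psi=We^\psi$. The positive function $v=e^{\omega-\psi}$ solves $\operatorname{div}_h(e^{2\psi}\nabla v)=0$.

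As $\|\partial\psi\|_{L^4}$ is small, Trudinger's inequality on balls shows that $e^{2\psi}$ is an $A_2$ weight with a uniform constant. By the Harnack inequality for such weights \cite{FKS}, $C^{-1}\le v/v(0)\le C$ on $B_{3/2}$. Apply the interior $W^{2,3}$ estimate to $\Delta_hv=-2\langle d\psi,dv\rangle$. The right side can be absorbed, because $W^{2,3}\subset W^{1,12}$ and $\|\partial\psi\|_{L^4}$ is small. So $v/v(0)$ is bounded in $W^{2,3}(B_1)$, and we take $\vartheta=\log v$.
\end{proof}

Let $g_j$ be as in Theorem \ref{four}. By \eqref{pos}, $\int|\Rm_{g_j}|^2dv_{g_j}\le C$. If $(M,g_0)$ is conformal to the round sphere, fix three distinct points. The M\"obius group is transitive on such triples. After pulling back $g_j$, we may thus assume that these points have mutual $g_j$-distances at least $\frac12\operatorname{diam}(g_j)$. Put
\[
r_j=\min\{1,\ \inj(g_j),\ (\sup|\Rm_{g_j}|)^{-1/2},\ \min e^{u_j}\},\qquad\tilde g_j=r_j^{-2}g_j=\sigma_j^{-2}g_0.
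\]
Then $\sigma_j\le1$ and $\inj(\tilde g_j)\ge1$. By Lemma \ref{deriv} with $K=r_j^{-2}$, the curvature of $\tilde g_j$ and all its covariant derivatives are uniformly bounded. The Harnack inequality and the gradient estimate for
\[
-6\Delta_{\tilde g_j}\sigma_j+R_{\tilde g_j}\sigma_j=R_{g_0}\sigma_j^3
\]
give
\begin{equation}\label{lip}
|d\sigma_j|_{g_0}=|d\log\sigma_j|_{\tilde g_j}\le C.
\end{equation}
By \eqref{sch} and induction, all higher $\tilde g_j$-derivatives of $\log\sigma_j$ are bounded too.

Suppose that $r_j\ge c$ along a subsequence. Since the volume is fixed, the diameter is bounded. By \eqref{lip} the oscillation of $u_j$ is bounded, and then so is $u_j$. Hence $u_j$ is bounded in every $C^m$, and the theorem follows. \emph{From now on we assume that $r_j\to0$ and seek a contradiction.} Note that $\Vol(\tilde g_j)\to\infty$.

Take points $x_j\in M$ and put $s_j=\sigma_j(x_j)$. Along a subsequence $(M,s_j^{-2}g_0,x_j)$ converges to a space $(Y,h)$. This is either $\R^4$, with convergence in normal coordinates, or $M$ with a multiple of $g_0$. By \eqref{lip} we may assume that $\sigma_j/s_j$ converges locally uniformly to a Lipschitz function $\sigma\ge0$, and smoothly on $X=\{\sigma>0\}$. We call $(X,g_X)$, with $g_X=\sigma^{-2}h$, a \emph{bubble}. It is complete because $\sigma$ is Lipschitz, it is noncompact because $\Vol(\tilde g_j)\to\infty$, and $\int_X|\Rm|^2<\infty$. For large $j$ we identify compact subsets of $X$ with subsets of $M$.

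\begin{lem}\label{ends}
Every bubble has the following properties.

{\rm(i)} The set $Y\setminus X$ is finite.

{\rm(ii)} Near $p\in Y\setminus X$ put $z=y/|y|^2$ and $\hat h=|y|^{-4}h$, where $y$ are $h$-normal coordinates at $p$. Near infinity in $Y=\R^4$ let $z=y$ be the standard coordinates and $\hat h=\delta$. On each of these ends write $g_X=e^{2\omega}\hat h$. Then $\partial\omega\in L^4(dz)$ and $\partial^2\omega\in L^2(dz)$ near $z=\infty$.

{\rm(iii)} If $Y=\R^4$ and $\|\Rm\|_{L^2(X)}$ is small enough, then $X=\R^4$ and
\[
\|\partial\log\sigma\|_{L^4}+\|\partial^2\log\sigma\|_{L^2}\le C\|\Rm\|_{L^2(X)}.
\]
\end{lem}
\begin{proof}
(i) We may assume that the measures $|\Rm|^2dv$ converge weakly on $Y$. Outside a finite set $S$ of large atoms, Lemma \ref{reg} applies on small balls. Since $Y\setminus S$ is connected and meets $X$, the functions $\log(\sigma_j/s_j)$ are bounded in $H^2_{loc}(Y\setminus S)$. By the Adams inequality $\sigma^{-4}$ is locally integrable there. A Lipschitz function with this property has no zero.

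(ii) We have $\partial^m(\hat h-\delta)=O(|z|^{-2-m})$. So \eqref{sch} gives
\begin{equation}\label{hess}
|\partial^2\omega|\le a+C|\partial\omega|^2,\qquad a=C(e^{2\omega}|\Rm|+|z|^{-4})\in L^2.
\end{equation}
Let $\Omega_s=\{s<|z|<2s\}$ and $t_i\to\infty$. By Lemma \ref{reg}, a subsequence of $\omega(t_i\,\cdot)$ converges modulo constants in $W^{1,4}_{loc}(\R^4\setminus\{0\})$ to some $\omega_\infty\in W^{2,3}_{loc}$. By \eqref{sch}, the positive function $v=e^{-\omega_\infty}$ solves $2v\,\partial^2v=|\partial v|^2\delta$. So $v$ is a constant or a multiple of $|z|^2$. By continuity in $s$, one of
\[
\|\partial\omega\|_{L^4(\Omega_s)},\qquad\|\partial(\omega+2\log|z|)\|_{L^4(\Omega_s)}
\]
tends to $0$ as $s\to\infty$. In the second case the mean of $\omega$ on $\Omega_s$ is $(-2+o(1))\log s$. This is impossible, since the Lipschitz bound on $\sigma$ gives $e^\omega\ge c/|z|$.

Put $Q(s')=\|\partial\omega\|_{L^4(s<|z|<s')}$. Apply the Sobolev inequality to $\partial\omega$ times a cutoff which equals $1$ on this annulus and is supported in $s/2<|z|<2s'$. By \eqref{hess}, $Q(s')\le o(1)+CQ(s')^2$ as $s\to\infty$, uniformly in $s'\geq s$. Since $Q$ is continuous and $Q(s)=0$, it is bounded when $s$ is large. Together with \eqref{hess} this proves (ii).

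(iii) Let $\omega=-\log\sigma$. Let $s_*$ be the largest value of $|p|$ for $p\in Y\setminus X$, or $0$ if there is no such point. For $s>s_*$ put $Q(s)=\|\partial\omega\|_{L^4(|y|>s)}$. The Sobolev inequality on the exterior of a ball and \eqref{sch} give $Q\le C\|\Rm\|_{L^2}+CQ^2$. Since $Q(\infty)=0$, we get $Q\le C\|\Rm\|_{L^2}$ for all $s>s_*$. By (ii), near a point $p\in Y\setminus X$ we have $|\partial\omega|=2/|y-p|$ up to an $L^4$ function. This is incompatible with the bound if $|p|=s_*$. Hence $X=\R^4$, and the estimate follows from \eqref{sch}.
\end{proof}

\begin{lem}\label{nonflat}
There is a bubble which is not flat.
\end{lem}
\begin{proof}
The ends of a bubble are diffeomorphic to $S^3\times[0,\infty)$, so they lift to the universal cover. Since $\R^4$ has one end, a flat bubble has one end and is isometric to $\R^4$. Suppose that all bubbles are flat. Then $\sup|\Rm_{\tilde g_j}|\to0$ and $\inj(\tilde g_j)\to\infty$. By the definition of $r_j$, we have $\sigma_j(x_j)=1$ for some $x_j$. The corresponding bubble is $M$ minus one point. Thus $M$ is simply connected and locally conformally flat, and by Kuiper's theorem it is conformal to the round sphere. Two of the three fixed points lie in $X$, so $\operatorname{diam}(\tilde g_j)$ is bounded. As the curvature is bounded, this contradicts $\Vol(\tilde g_j)\to\infty$.
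\end{proof}

\subsection{Local inequalities}
For a metric $g$ conformal to $g_0$ put $d\mu=|\Rm_g|^2dv_g+dv_{g_0}$.

\begin{defi}
An \emph{$\e$-chart} for $g$ at $x$, of radius $\rho\le\e$, is a map $y\mapsto\exp^{g_0}_x(\rho y)$, $y\in B_{30}$, in which $g=e^{2\omega}h$ with $h=\rho^{-2}g_0$ and $\|\omega\|_{H^2(B_{30})}\le\e$.
\end{defi}

In such a chart $h=\delta+O(\rho^2)$ in every $C^m$.

\begin{lem}\label{local}
For every $\theta>0$ there are $f\in\mathcal A$ and $\e>0$ such that, in every $\e$-chart and for every $0\le w\in C_c^\infty(B_1)$,
\[
\int w\,(E_f(g)-U_g)\,dv_g\le\theta\,\|w\|_{C^{10}}\,\mu(B_{10}).
\]
\end{lem}
\begin{proof}
Consider the M\"obius maps
\[
\Phi(y)=e^a\frac{y+b|y|^2}{1+2b\cdot y+|b|^2|y|^2},\qquad\log|\Phi'|=a-2b\cdot y+O(|b|^2),
\]
where $|\Phi'|$ is the linear stretch factor. We have $\Phi^*g=e^{2\omega'}h'$ with $\omega'=\omega\circ\Phi+\log|\Phi'|$ and $h'=\delta+O(\rho^2)$. For small $(a,b)$, the means of $\omega\circ\Phi$ and of its gradient on $B_8$ are continuous in $(a,b)$ and are $O(\e)$. By Brouwer's theorem we can choose $(a,b)=O(\e)$ so that $\omega'$ and $\partial\omega'$ have mean zero on $B_8$. Then $\Phi(B_8)\subset B_{10}$ and $B_1\subset\Phi(B_2)$. The Poincar\'e and Sobolev inequalities and \eqref{sch} give
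\[
\|\omega'\|_{H^2(B_8)}\le C\|\Rm_g\|_{L^2(B_{10},dv_g)}+C\rho^2+C\|\omega'\|^2_{H^2(B_8)}.
\]
The left side is $O(\e)$, so the last term can be absorbed. Since $\rho^4\le C\Vol_{g_0}(B_{10})$,
\[
\|\omega'\|_{H^2(B_8)}+\|h'-\delta\|_{C^2(B_8)}\le C\min\{\e,\mu(B_{10})^{1/2}\}.
\]
Cut off $\omega'$ and $h'-\delta$ between $B_6$ and $B_8$ to get a metric on $\T$. By locality and Lemma \ref{length}, this does not change $E_f$ on $B_2$. Take $f$ from Lemma \ref{quad} for a parameter $\theta'$. That lemma and \eqref{cubic} bound the integral by $(C\theta'+C_f\e)\|w\|_{C^{10}}\mu(B_{10})$. Choose first $\theta'$ and then $\e$.
\end{proof}

The next lemma shows that a bubble contributes nothing when seen from a much larger scale. On an end of $X$, define
\[
\ell(s)=s\exp(\text{mean of $\omega$ on }\Omega_s).
\]
By Lemma \ref{ends}(ii), $s\ell'(s)/\ell(s)\to1$. So for large $T$ there is a unique large $s_T$ with $\ell(s_T)=T$. For $\Lambda>0$, let $X_{T,\Lambda}$ be the compact set obtained from $X$ by removing $\{|z|>\Lambda s_T\}$ from each end, where $s_T$ depends on the end.

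\begin{lem}\label{core}
Fix a bubble $X$, $f\in\mathcal A$ and $\Lambda\ge1$, and put $g_T=T^{-2}g_X$. Then
\[
\int_{X_{T,\Lambda}}|E_f(g_T)|\,dv_{g_T}\to0\qquad\text{as }T\to\infty.
\]
\end{lem}
\begin{proof}
In the coordinates $\zeta=z/s_T$ we have $g_T=e^{2\omega_T}h_T$. Here $\omega_T\to0$ in $H^2$ and $h_T\to\delta$ smoothly, on compact subsets of $\R^4\setminus\{0\}$. By the Adams inequality $\Omega_s$ has $g_X$-volume comparable to $\ell(s)^4$. Hence
\begin{equation}\label{vol}
\limsup_{T\to\infty}\Vol_{g_T}(X_{T,\eta})\le C\eta^4\qquad\text{for every }\eta>0.
\end{equation}
On each end cut off $\omega_T$ and $h_T-\delta$ in $\Lambda+4<|\zeta|<\Lambda+5$, and close up the end as a flat torus of side $4(\Lambda+5)$. This gives a closed manifold $Z_T$ of bounded volume. By locality and Lemma \ref{length}, $E_f$ is unchanged on $X_{T,\Lambda}$. Let $Z$ be the disjoint union of the flat tori. We show that the spectral data of $Z_T$ converge to those of $Z$.

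\emph{Step 1: a uniform Sobolev inequality.} For $\varphi$ supported in an end, \eqref{conf} gives
\[
\int|d\varphi|^2dv_{g_X}=\int\big(|d(e^\omega\varphi)|^2+W(e^\omega\varphi)^2\big)dv_{\hat h},\qquad\int\varphi^4dv_{g_X}=\int(e^\omega\varphi)^4dv_{\hat h}.
\]
Far out $\|W\|_{L^2}$ is small, so $\|\varphi\|_4\le C\|d\varphi\|_2$ there. By a partition of unity, $\|\varphi\|_4\le C\|d\varphi\|_2+C\|\varphi\|_{L^2(D)}$ for all $\varphi\in C_c^\infty(X)$, with $D$ compact. The last term can be dropped. Otherwise Rellich's theorem would produce a nonzero constant in $L^4(X)$, whereas $X$ has infinite volume.

The resulting inequality is scale invariant, so it holds for $g_T$. On the part $|\zeta|>1$ of the tori use the same two identities. Join the two estimates with a fixed cutoff in $\zeta$, whose gradient is bounded in $L^8(Z_T)$. The error is $C\|\varphi\|_{8/3}$, and interpolation gives
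\[
\|\varphi\|_4\le C(\|d\varphi\|_2+\|\varphi\|_2)\qquad\text{on }Z_T.
\]
By Nash's heat kernel bound, $Z_T$ has at most $C(1+\lambda)^2$ eigenvalues below $\lambda$.

\emph{Step 2: convergence.} Let $\lambda_i^T,\varphi_i^T$ be the eigenvalues and orthonormal eigenfunctions of $Z_T$. Smooth functions vanishing near the points $\zeta=0$ are dense in $H^1(Z)$. So $\limsup\lambda_i^T\le\lambda_i(Z)$ by the min-max principle. By Step 1, $\varphi_i^T$ is bounded in $L^4$. By \eqref{vol}, its $L^2$ norm on $X_{T,\eta}$ is at most $C_i\eta+o(1)$.

Outside $X_{T,\eta}$ the functions $e^{\omega_T}\varphi_i^T$ are bounded in $H^1$, with a limiting bound independent of $\eta$. Along a subsequence $e^{2\omega_T}\varphi_i^T$ therefore converges in $L^2$ away from the points $\zeta=0$. The limits are orthonormal and lie in $H^1(Z)$. By density they are eigenfunctions, with eigenvalues $\lim\lambda_i^T$. The upper bound then forces $\lambda_i^T\to\lambda_i(Z)$, and the limits form a basis.

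On $Z$ we have $K_f=c_f$ by locality. Since $K_f=\sum f(\lambda_i^T)(\varphi_i^T)^2$ on $Z_T$, and the tails are uniformly small by Step 1, we get $\|K_f-c_f\|_{L^1(Z_T)}\to0$. The scalar curvature is bounded in $L^2(Z_T)$ and tends to $0$ in $L^2$ outside $X_{T,\eta}$. Thus $\int R\varphi_i^T\to0$ for each $i$. As $F(\lambda)\to0$ at infinity, $\|F(-\Delta)R\|_{L^2(Z_T)}\to0$. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{four}}
By Lemma \ref{nonflat} and \eqref{pos} there are a bubble $X^1$ and a closed unit ball $D\subset X^1$ with $\int_DU\,dv=2c_0>0$. Let $\theta>0$ be small, and take $f,\e$ from Lemma \ref{local}. We are free to decrease $\e$.

Let $\e_1$ be a small multiple of $\e$. Call a bubble \emph{small} if $Y=\R^4$ and $\|\Rm\|_{L^2}\le\e_1$. Any other bubble carries $\mu$-mass at least $\min\{\e_1^2,\Vol(g_0)\}$, and $\mu(M)\le C$. So, along a subsequence, we can find finitely many bubbles $X^1,\dots,X^n$ with the following property. Their base points diverge from each other in $\tilde g_j$, and every bubble whose base points diverge from all of them is small. Put
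\[
g=T^{-2}\tilde g_j,\qquad\mathcal C=X^1_{T,\Lambda}\cup\dots\cup X^n_{T,\Lambda}\subset M.
\]

\noindent\textbf{Claim:} If $\Lambda$, then $T$, and then $j$ are large enough, $g$ has an $\e$-chart at every point of $M\setminus\mathcal C$.

\noindent\emph{Proof of the claim.} For a point $x$ of a bubble set
\[
b(\rho)=\rho\exp\big(\text{mean of $-\log\sigma$ on }B_h(x,30\rho)\big),
\]
computed in normal coordinates. If $b(\rho)=T$, the conformal exponent of $T^{-2}g_X$ in the chart of radius $\rho$ has mean zero. Its $H^2$ norm is then at most
\begin{equation}\label{osc}
C\big(\|\partial\log\sigma\|_{L^4}+\|\partial^2\log\sigma\|_{L^2}\big),\qquad\text{with norms on }B_h(x,30\rho).
\end{equation}

On a small bubble, Lemma \ref{ends}(iii) gives $\rho b'/b=1+O(\e_1)$. So $b$ takes the value $T$, and \eqref{osc} is less than $\e/2$.

Next let $x$ lie in an end of $X^a$ with $|z|\ge\Lambda s_T$. There $-\log\sigma$ is $\omega$ or $\omega-2\log|y|$. By Lemma \ref{ends}(ii), for $\rho\le\eta|y(x)|$ the quantity \eqref{osc} is at most $C\eta+o(1)$ as $T\to\infty$. Fix $\eta$ so that this is less than $\e/2$. For large $T$,
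\[
b(\eta|y(x)|)\ge c\eta\,\ell(|z(x)|)\ge c\eta\Lambda^{1/2}T.
\]
Take $\Lambda\ge(c\eta)^{-2}$. Since $b(0+)=0$, we have $b(\rho)=T$ for some $\rho\le\eta|y(x)|$. If $Y=M$, this radius tends to $0$ as $T\to\infty$.

Fix such $\Lambda,T$, and suppose that along a subsequence there are points $x_j\notin\mathcal C$ with no $\e$-chart. After passing to a further subsequence, they either converge to a point of some $X^a$ as above, or are the base points of a small bubble. In both cases smooth convergence transfers the chart just found to $g$. If $Y=\R^4$, its $g_0$-radius tends to $0$ as $j\to\infty$. This contradiction proves the claim.

\medskip
Suppose that two $\e$-charts have radii $\rho'\le\rho$ and that their balls $B_{10}$ meet. The unit ball of the smaller chart lies in the larger chart. By the Adams inequality its $g$-volume is at least $c$, and at most $C(\rho'/\rho)^2$. So $\rho'$ and $\rho$ are comparable.

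By Vitali's lemma we can choose $\e$-charts whose balls $B^i_{1/10}$ are disjoint and whose balls $B^i_{1/2}$ cover $M\setminus\mathcal C$. They are finite in number, since each $B^i_{1/10}$ has $g$-volume at least $c$. By comparability the balls $B^i_{10}$ have bounded multiplicity. Let $0\le\chi_i\le1$ be a standard cutoff, equal to $1$ on $B^i_{1/2}$ and supported in $B^i_1$. Put
\[
w_i=\chi_i\prod_{l<i}(1-\chi_l)\quad(i\ge1),\qquad w_0=\prod_l(1-\chi_l).
\]
Then $\sum_{i\ge0}w_i=1$, the function $w_0$ vanishes outside $\mathcal C$, and $\|w_i\|_{C^{10}}\le C$ in the $i$-th chart. Adding the inequalities of Lemma \ref{local}, we get
\begin{equation}\label{sum}
\int_M(1-w_0)(E_f(g)-U_g)\,dv_g\le C\theta\mu(M)\le C_1\theta,
\end{equation}
where $C_1$ is independent of $\theta,\e,\Lambda,T,j$.

By Lemma \ref{core}, locality and smooth convergence, for $T$ and then $j$ large,
\begin{equation}\label{inner}
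\int_Mw_0|E_f(g)|\,dv_g\le\theta.
\end{equation}
The set $D$ has $g$-diameter less than $1$, and $\int_DU_g\,dv_g\ge c_0$. If $D$ met some $B_1^i$, Lemma \ref{length} would give $D\subset B^i_3$, and so $c_0\le C\e^2$. For small $\e$ this is false. Thus $w_0=1$ on $D$. With \eqref{pos}, \eqref{sum} and \eqref{inner} we obtain
\begin{equation}\label{gap}
\int_M(E_f(g)-U_g)\,dv_g\le(C_1+1)\theta-c_0\le-\frac{c_0}2
\end{equation}
for all large $j$, provided $\theta$ was chosen small enough.

Finally $g=g_j/t_j$, where $t_j=T^2r_j^2\to0$. By \eqref{int} and isospectrality, the left side of \eqref{gap} equals
\[
\int_M\big(E_{f_{t_j}}(g_1)-U_{g_1}\big)\,dv_{g_1}.
\]
This tends to $0$ by Lemma \ref{basic}(ii). The contradiction proves the theorem. \hfill$\Box$

\section{Three-manifolds and the subcritical case}
In this section we prove Theorem \ref{three}. If $N\le3$, then \eqref{pos} gives the curvature bound with $p=2>N/2$. So in all cases $\int|\Rm|^p\le C$ with $p>N/2$ and $p\ge2$, and Lemma \ref{deriv} applies. Constants may now depend on this bound. We drop the index $j$ and put
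\[
K=\max\{1,\sup|\Rm|\},\qquad r=\min\{\inj,K^{-1/2}\}.
\]
Suppose that $r\ge c$ along a subsequence. Then all derivatives of the curvature are bounded by Lemma \ref{deriv}, and the diameter is bounded because the volume is fixed. The conclusion follows from the smooth Cheeger--Gromov compactness theorem \cite{H2}. It remains to exclude $r\to0$.

\medskip
\emph{Step 1: the curvature scale is much larger than $r$.} Let $S_m=\sup|\nabla^m\Rm|$. Landau's inequality along geodesics gives $S_m^2\le C_mS_{m-1}S_{m+1}$. Hence $S_m\le CS_0^{1-m/l}S_l^{m/l}$ for $l>m$. Lemma \ref{deriv}, with $l$ large, gives
\begin{equation}\label{Sm}
S_m\le C_{m,\eta}\,r^{-\eta}K^{1+m/2}\qquad\text{for every }\eta>0.
\end{equation}
In particular $S_1\le C_\eta r^{-1-\eta}K$. If $K>1$, then $|\Rm|\ge K/2$ on a ball of radius $c_\eta r^{1+\eta}$, and so $K^pr^{N(1+\eta)}\le C_\eta$. Since $p>N/2$, there is $\kappa\in(0,\frac12)$ with
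\[
K\le Cr^{-2+4\kappa}.
\]
Thus $r=\inj$ for large $j$. Put $s=r^{1-\kappa}$. By \eqref{Sm} with $\eta=\kappa$, we have $s^{m+2}S_m\to0$ for every $m$. So $\exp_x$ is a local diffeomorphism on the closed ball $V_x\subset T_xM$ of radius $s$. After rescaling to the unit ball, the metrics $\exp_x^*g$ converge to the Euclidean metric in $C^\infty$, uniformly in $x$.

\medskip
\emph{Step 2: a lower bound for the heat kernel.} Let $p_t$ be the heat kernel of $M$, and let $q_t^x$ be the Dirichlet heat kernel of $(V_x,\exp_x^*g)$. For $\varphi\ge0$, the maximum principle shows that $(e^{t\Delta}\varphi)\circ\exp_x$ dominates the Dirichlet solution with initial value $\varphi\circ\exp_x$. Letting $\varphi$ concentrate at $x$, we get
\begin{equation}\label{images}
p_t(x,x)\ge\sum_{v\in V_x,\ \exp_xv=x}q_t^x(0,v).
\end{equation}
By Step 1 the Minakshisundaram--Pleijel parametrix on $V_x$ has uniform bounds after rescaling. Take $t=r^2$, so that $t/s^2=r^{2\kappa}\to0$. Then for every $l$,
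\begin{gather}
q_t^x(0,0)=(4\pi t)^{-N/2}\sum_{m\le l}\alpha_m(x)t^m+O\big(r^{-N+2\kappa(l+1)}\big),\label{diag}\\
q_t^x(0,v)\ge cr^{-N}\qquad\text{for }|v|\le4r,\label{off}
\end{gather}
uniformly in $x$ and $j$. Fix $l$ with $2\kappa(l+1)>N$.

\medskip
\emph{Step 3: the short loop.} Since $\inj=r<\pi K^{-1/2}$, Klingenberg's lemma gives a geodesic loop of length $2r$, based at a point $x_0$. Let $x\in B_g(x_0,r)$ and write $x_0=\exp_xv_0$ with $|v_0|<r$. The lift of the loop starting at $v_0$ is a geodesic of length $2r\ll s$ in the almost Euclidean ball $V_x$. So it ends at a point $v_1\ne v_0$.

Now lift the segment from $x_0$ to $x$. The lift starting at $v_0$ ends at $0$. By uniqueness of lifts, the one starting at $v_1$ ends at some $v\ne0$. We have $\exp_xv=x$ and $|v|\le4r$. Thus, on a set of volume at least $cr^N$, the sum in \eqref{images} has a second term which satisfies \eqref{off}.

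All terms in \eqref{images} are nonnegative, and the total volume is fixed. Integrating and using \eqref{diag}, we obtain
\[
\Tr e^{t\Delta}-(4\pi t)^{-N/2}\sum_{m\le l}a_mt^m\ge c-o(1),\qquad t=r^2\to0.
\]
The left side is the same function of $t$ for all the manifolds. By \eqref{heat} it is $O(t^{l+1-N/2})$, which tends to $0$. This contradiction proves Theorem \ref{three}. \hfill$\Box$

\end{document}
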